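\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\Diamond$}}{\end{proof}}

\newcommand{\XP}{\textsf{XP}}
\newcommand{\FPT}{\textsf{FPT}}
\newcommand{\NP}{\textsf{NP}}
\newcommand{\Wone}{\textsf{W}[1]}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\problemdef}[4]{\par\medskip\noindent\fbox{\parbox{0.97\textwidth}{\textsc{#1} #2\\[2pt]
\begin{tabular}{@{}lp{0.82\textwidth}}\textsf{Input:}&#3\\ \textsf{Problem:}&#4\end{tabular}}}\par\medskip}

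\title{Parameterizing Directed Path Partitions\\ by the Independence Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Gallai--Milgram theorem, a digraph of independence number $\alpha$ can be partitioned into at most $\alpha$ paths. We prove that a \emph{minimum} path partition can be computed in polynomial time for every fixed~$\alpha$. We obtain the same result for Hamiltonian paths and cycles, where no polynomial-time algorithm was known even for $\alpha=2$, and for longest paths and cycles. All these results follow from one theorem: for fixed $\alpha$ and $k$, one can find in polynomial time $k$ disjoint paths with prescribed ends that cover a vertex set of maximum weight. We also show that \textsc{Path Partition} on digraphs is \Wone-hard when parameterized by $\alpha$, even for one path. So the problem is in \XP{} but unlikely to be in \FPT, whereas its undirected version is known to be in \FPT.
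\end{abstract}

\section{Introduction}

\textsc{Path Partition} (\textsc{PP}) asks for the smallest number of disjoint paths that cover all vertices of a graph or digraph. The case of one path is \textsc{Hamiltonian Path}, so bounding the number of paths does not help, and an efficient algorithm has to exploit the structure of the input. Fernau, Foucaud, Mann, Padariya and Rao~\cite{FFMPR} studied \textsc{PP} and its induced and shortest path variants under several structural parameters. They asked which further parameters make these problems tractable, and whether positive results for undirected graphs survive on digraphs.

In this paper we treat the parameter with the oldest link to \textsc{PP}, the independence number~$\alpha$. Gallai and Milgram~\cite{GM} proved in 1960 that $\alpha(D)$ paths suffice to partition any digraph $D$. Their theorem contains Dilworth's theorem on partial orders and R\'edei's theorem that tournaments have Hamiltonian paths. Its proof is constructive, but it does not tell whether fewer paths would do.

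For undirected graphs, this was recently resolved by Fomin, Golovach, Jedli\v{c}kov\'a, Kratochv\'il, Sagunov and Simonov~\cite{FGJKSS}: \textsc{PP}, \textsc{Hamiltonian Cycle} and several generalizations are in \FPT{} when parameterized by~$\alpha$. Their starting point is that every component left by a separator has smaller independence number than the whole graph. Strong components of digraphs do not have this property, as tournaments show. To our knowledge, it was open whether a Hamiltonian path or cycle can be found in polynomial time in digraphs with $\alpha=2$; see~\cite{GGGHVY} for recent questions of this kind.

\medskip
\noindent\textbf{Further related work.}
Digraphs with $\alpha=1$ are called \emph{semicomplete}. Hamiltonian paths and cycles are easy to find in them, but prescribing the two ends of a Hamiltonian path already requires the algorithm of Bang-Jensen, Manoussakis and Thomassen~\cite{BMT}. See~\cite{BYZ} for recent work on longest paths with prescribed ends in this class. For $\alpha=2$, Chen and Manalastas~\cite{CM} showed that strong connectivity is sufficient for a Hamiltonian path.

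More is known when the paths need not cover the digraph. For a fixed number $k$ of terminal pairs, Chudnovsky, Scott and Seymour solved \textsc{Disjoint Paths} in polynomial time on semicomplete digraphs~\cite{CSS15}, and on digraphs partitioned into a fixed number $h$ of semicomplete digraphs~\cite{CSS19}. They left the case of bounded $\alpha$ open, and suspected that $\alpha=2$ might be \NP-complete. The arc-disjoint version is polynomial for fixed $k$ and $\alpha$~\cite{FS}. Gomes, Lopes and Sau~\cite{GLS} proved that \textsc{Disjoint Paths} is \Wone-hard for the parameter $k+h$, and gave a corrected proof that it is \NP-complete on tournaments when $k$ is unbounded.

\begin{table}[tbh]\centering
\begin{tabular}{|c|c|c|}\hline
input & \textsc{PP} & \textsc{Hamiltonian Cycle}\\\hline\hline
undirected, parameter $\alpha$ & \FPT~\cite{FGJKSS} & \FPT~\cite{FGJKSS}\\\hline
directed, $\alpha=1$ & polynomial, see~\cite{BG} & polynomial, see~\cite{BG}\\\hline
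directed, any fixed $\alpha\ge2$ & \textbf{polynomial} & \textbf{polynomial}\\\hline
directed, parameter $\alpha$ & \textbf{in \XP, \Wone-hard} & \textbf{in \XP, \Wone-hard}\\\hline
\end{tabular}
\caption{Complexity in terms of the independence number. Bold entries are proved here.}
\label{tab}
\end{table}

\noindent\textbf{Our contribution.}
We determine the parameterized complexity of \textsc{PP} on digraphs with respect to~$\alpha$; see Table~\ref{tab}. Our main result, Theorem~\ref{thm:main}, gives a polynomial-time algorithm for every fixed $\alpha$. It applies to the more general task of linking $k$ given pairs by disjoint paths that cover as much vertex weight as possible, for fixed $k$. This task also contains the Hamiltonian and longest cycle problems and, with zero weights, the problem left open in~\cite{CSS19}. Theorem~\ref{thm:hard} shows that the degree of the polynomial must grow with $\alpha$, unless $\FPT=\textsf{W}[1]$.

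The algorithm is a dynamic program over vertex subsets, in the style of Held and Karp~\cite{HK}. It visits only \emph{sparse} sets, those not entered by a large complete bipartite subdigraph. There are polynomially many of them, by the Sauer--Shelah lemma. Three steps show that they suffice.
\begin{enumerate}
\item A solution can be built along a chain of sparse sets unless it has a \emph{ring}. This is a short cyclic sequence of large families of subpaths, each completely joined to the next.
\item A ring lets us reroute the solution \emph{without uncovering any vertex}. If the joining arcs come from an acyclic spanning subdigraph $F$ of bounded independence number, the rerouting saves an arc outside $F$. So some optimal solution has no such ring.
\item A suitable $F$ need not exist, even in tournaments. However, rings also show that certain arcs can be added to the input without changing the optimum. Once all of them are added, $F$ exists and can be computed.
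\end{enumerate}

Several ideas come from earlier work. Tracing paths through a nested sequence of sets from a polynomial family is the strategy of~\cite{CSS15,CSS19}. Rings are related to the cyclic alternation patterns that are used in~\cite{CSS19} to shorten paths; that operation discards vertices, which we cannot afford. Adding arcs that do not affect the answer is in the spirit of the Bondy--Chv\'atal closure~\cite{BC}. The proof of Lemma~\ref{lem:acyclic} adapts, in the complement digraph, the shortest path decomposition that Klingelhoefer and Newman~\cite{KN} used for coloring.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:def} fixes notation and recalls two classical tools. The hardness result is proved in Section~\ref{sec:hard}, and the algorithm is developed in Section~\ref{sec:xp}; these two sections are independent. Section~\ref{sec:var} derives the results on cycles and longest paths, and Section~\ref{sec:concl} lists open problems.

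\section{Definitions}\label{sec:def}

Digraphs are finite and have no loops or parallel arcs, but may have cycles of length two. Paths and cycles are directed, and a path may be a single vertex. The first and last vertex of a path are its \emph{start} and its \emph{end}. \emph{Disjoint} always means vertex-disjoint. A \emph{linkage} $\cP$ is a set of disjoint paths. We write $V(\cP)$, $\In(\cP)$ and $\Out(\cP)$ for its sets of vertices, starts and ends. The \emph{pattern} of $\cP$ is the set of pairs (start, end) of its paths. A \emph{path partition} of $D$ is a linkage with vertex set $V(D)$.

\problemdef{Directed Path Partition}{(\textsc{DPP})}{A digraph $D$ and an integer $k$.}{Does $D$ have a path partition with at most $k$ paths?}

\problemdef{Maximum Weight Linkage}{(\textsc{MWL})}{A digraph $D$, weights $w\colon V(D)\to\mathbb Z_{\ge0}$ in binary, and a set $\Pi$ of $k$ ordered pairs of vertices.}{Find a linkage $\cL$ with pattern $\Pi$ that maximizes $w(V(\cL))$, or report that no linkage has pattern $\Pi$.}

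\subsection{Graph notions and tools}

Two vertices are \emph{adjacent} if an arc joins them in at least one direction, and $\alpha(D)$ is the largest size of a set of pairwise non-adjacent vertices. The letter $\alpha$ alone denotes a positive integer. We write $N^+(v)$ and $N^-(v)$ for the out- and in-neighborhood of $v$, and $[m]=\{1,\dots,m\}$. An \emph{$s$-set} is a set of size $s$. We write $U\Rightarrow W$ (in a digraph $G$) if $uw$ is an arc of $G$ for all $u\in U$ and $w\in W$. This forces $U\cap W=\emptyset$.

We need the following known strengthening of the Gallai--Milgram theorem; see~\cite[Chapter~19]{BM}. We include the proof because we must keep track of the arcs used.

\begin{lemma}\label{lem:merge}
Let $G$ be a spanning subdigraph of $D$ with $\alpha(G)\le\alpha$, and let $\cP$ be a linkage in $D$ with more than $\alpha$ paths. In polynomial time one can find a linkage $\cP'$ with $|\cP|-1$ paths, using only arcs of $\cP$ and of $G$, such that $V(\cP')=V(\cP)$, $\In(\cP')\subseteq\In(\cP)$ and $\Out(\cP')\subseteq\Out(\cP)$.
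\end{lemma}
\begin{proof}
We use induction on $|V(\cP)|$. There is an arc $uv$ of $G$ with $u,v\in\Out(\cP)$. If $v$ is a one-vertex path, append it to the path ending at $u$. Otherwise let $v^-$ be the predecessor of $v$, delete $v$, and apply induction. Only one end is lost, so $v^-$ or $u$ is still an end. Append $v$ to $v^-$ if $v^-$ is an end, and to $u$ otherwise.
\end{proof}

Starting from one-vertex paths, we see that every subset of $V(G)$ can be partitioned into at most $\alpha$ paths of $G$ in polynomial time.

\begin{lemma}\label{lem:ramsey}
For all $\alpha,s\ge1$ there is $R=R(\alpha,s)\ge s$ with the following property. If $\alpha(G)\le\alpha$ and $X_0,\dots,X_\alpha\subseteq V(G)$ are sets of size at least $R$, not necessarily disjoint, then there are $i\ne j$ and $s$-sets $U\subseteq X_i$, $W\subseteq X_j$ with $U\Rightarrow W$.
\end{lemma}
\begin{proof}
Replace the sets by pairwise disjoint subsets of size $\lfloor R/(\alpha+1)\rfloor$. For each pair $i<j$ in turn, color $(u,w)\in X_i\times X_j$ according to which of $uw$ and $wu$ are arcs, and use the bipartite Ramsey theorem to shrink both sets until the color is constant. If $R$ is large, every set keeps at least $s$ vertices. Choosing one vertex from each set does not give an independent set, so one of the constant colors contains an arc.
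\end{proof}

\section{\Wone-hardness for DPP}\label{sec:hard}

\begin{theorem}\label{thm:hard}
\textsc{Hamiltonian Cycle} on digraphs, and \textsc{DPP} with $k=1$, are \Wone-hard when parameterized by the independence number. They remain so when the parameter is the number of parts in a given partition of the digraph into tournaments.
\end{theorem}

\begin{proof}
We reduce from \textsc{Grid Tiling with $\le$}. An instance has a non-empty set $S_c$ of pairs of integers for each \emph{cell} $c\in[\kappa]^2$, where $\kappa\ge2$. A \emph{comparison} is a pair $K=(c,d)$ of cells with $d=c+(1,0)$ (type~1) or $d=c+(0,1)$ (type~2). We call $c$ its \emph{lower} and $d$ its \emph{upper} cell. The task is to choose $\sigma_c\in S_c$ for all $c$ such that $\sigma_c[\tau]\le\sigma_d[\tau]$ for every comparison $(c,d)$ of type $\tau$, where $\sigma[\tau]$ is the $\tau$-th coordinate of $\sigma$. This problem is \Wone-hard for the parameter $\kappa$~\cite[Section~14.4]{CFK}. We tag each pair with its cell, so that the sets $S_c$ are disjoint.

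\smallskip\noindent\textbf{Construction:}
A \emph{track} on an ordered set of labels $o_1<\dots<o_m$ is the tournament on $v_0,\dots,v_m$ with the \emph{steps} $v_{g-1}v_g$ for $g\in[m]$ and the \emph{backward arcs} $v_jv_i$ for $j\ge i+2$. Its \emph{bottom} is $v_0$ and its \emph{top} is $v_m$. The step $v_{g-1}v_g$ has label $o_g$; we call $v_{g-1}$ the \emph{exit} and $v_g$ the \emph{entry} of~$o_g$.

For each comparison $K=(c,d)$ of type $\tau$, create a track, also called $K$, on $S_c\cup S_d$. Order the labels by their $\tau$-th coordinate, placing $S_c$ before $S_d$ in case of ties.

The \emph{route} of a cell $c$ is the following sequence. List the comparisons containing $c$ in this order, omitting those that do not exist:
\[
\text{type 1 with $c$ lower,\quad type 1 with $c$ upper,\quad type 2 with $c$ lower,\quad type 2 with $c$ upper.}
\]
Between any two consecutive comparisons insert two new tracks on $S_c$ (ordered arbitrarily), first a \emph{guard} and then a \emph{relay}. Put a new vertex, the \emph{source}, at the beginning, and a new vertex, the \emph{sink}, at the end. For consecutive members $X,Y$ of the route and each $\sigma\in S_c$, add an arc with label $\sigma$ from the exit of $\sigma$ in $X$ to the entry of $\sigma$ in $Y$. Here the source serves as the exit, and the sink as the entry, of every label. These $|S_c|$ arcs form a \emph{link}.

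Let $K$ be on the route of $c$. Let $\mathrm{in}(K,c)$ be the bottom of the relay just before $K$, or the source if there is none. Let $\mathrm{out}(K,c)$ be the top of the first relay after $K$, or the sink if there is none. A \emph{wire} from $u$ to $v$ is a new vertex $z$ whose only arcs are $uz$ and $zv$. Fix a cyclic order of the comparisons, and add wires
\begin{itemize}
\item from the top of each guard to its bottom;
\item for each $K=(c,d)$, from the top of $K$ to $\mathrm{in}(K,c)$, and from $\mathrm{out}(K,d)$ to the bottom of $K$;
\item for each $K=(c,d)$ with cyclic successor $K'=(c',d')$, from $\mathrm{out}(K,c)$ to $\mathrm{in}(K',d')$.
\end{itemize}
Exactly one wire arrives at each bottom and each source, and exactly one leaves each top and each sink. The resulting digraph $D$ consists of $O(\kappa^2)$ tracks and $O(\kappa^2)$ further vertices. So it is partitioned into $O(\kappa^2)$ tournaments, and $\alpha(D)=O(\kappa^2)$.

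\smallskip
Suppose that $(\sigma_c)$ is a solution. Take all wires, all link arcs with a chosen label, and all steps whose label is not chosen. Consider $K=(c,d)$ and $e\in\{c,d\}$. The selected arcs lead from $\mathrm{in}(K,e)$ to the entry of $\sigma_e$ in $K$. They also lead from the exit of $\sigma_e$ in $K$ to $\mathrm{out}(K,e)$, covering the next guard if there is one. As $\sigma_c<\sigma_d$ in $K$, we obtain the path
\begin{gather*}
\mathrm{in}(K,d)\rightsquigarrow\text{entry of }\sigma_d\rightsquigarrow\text{top of }K\rightsquigarrow\mathrm{in}(K,c)\rightsquigarrow\text{entry of }\sigma_c\rightsquigarrow\text{exit of }\sigma_d\\
\rightsquigarrow\mathrm{out}(K,d)\rightsquigarrow\text{bottom of }K\rightsquigarrow\text{exit of }\sigma_c\rightsquigarrow\mathrm{out}(K,c).
\end{gather*}
The wires of the third kind join these paths into a Hamiltonian cycle.

Conversely, let $H$ be a Hamiltonian cycle of $D$. It passes through all wires.

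\begin{claim}\label{cl:one}
$H$ uses exactly one arc of every link.
\end{claim}
\begin{claimproof}
In $H$, equally many link arcs enter and leave each track. For a guard this number is positive, since otherwise $H$ could not leave the guard and its wire. The following relay has the same number. Links at a source or sink are used exactly once. So every link is used at least once.

Order the comparisons by type, and within a type by decreasing coordinate sum of the lower cell. All routes respect this order. By induction along it, the two links entering a comparison are used once each. Hence the two links leaving it are used twice in total, and so once each.
\end{claimproof}

The \emph{entering} and \emph{leaving} labels of a track are the labels of the link arcs of $H$ that enter and leave it.

\begin{claim}\label{cl:track}
On every track, $H$ follows the steps from the bottom to the exit of the smallest leaving label, and from the entry of the largest entering label to the top. The smallest leaving label is at most the smallest entering label, and the largest leaving label is at most the largest entering label. On a guard or relay, the entering and leaving labels are equal.
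\end{claim}
\begin{claimproof}
The cycle reaches $v_0$ by a wire. After traversing $v_0,\dots,v_j$ it cannot take a backward arc. So it follows the steps until it leaves at $v_{g-1}$, where $o_g$ is the smallest leaving label. No link arc of $H$ enters $v_1,\dots,v_{g-1}$, so all entering labels are at least $o_g$. Tracing $H$ backwards from the top gives the symmetric statements for the largest entering label $o_h$. On a guard or relay, $o_g$ and $o_h$ are the only labels used. Then no arc of $H$ enters $\{v_g,\dots,v_{h-1}\}$ from outside, so this set is empty and $g=h$.
\end{claimproof}

Consider $K=(c,d)$. For $e\in\{c,d\}$, let $x_e,y_e\in S_e$ be the labels with which the route of $e$ enters and leaves $K$. By Claim~\ref{cl:track}, $H$ leads from $\mathrm{in}(K,e)$ to the entry of $x_e$, and from the exit of $y_e$ to $\mathrm{out}(K,e)$, as in the first part of the proof. If $x_c>x_d$, the wire from the top of $K$ closes a non-spanning cycle in $H$. If $y_d<y_c$, so does the wire to the bottom of $K$. Using Claim~\ref{cl:track} again, we conclude that
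\[
x_c<x_d,\qquad y_c<y_d,\qquad y_c\le x_c,\qquad y_d\le x_d .
\]
In particular, passing a comparison of type $\tau$ never increases the $\tau$-th coordinate of the label of a route.

Let $\sigma_c$ be the label with which the route of $c$ leaves its last comparison of type~1. It enters its first comparison of type~2 with the same label. If $K=(c,d)$ has type~1, it is the last comparison of this type for $d$, so $\sigma_c[1]\le y_c[1]\le y_d[1]=\sigma_d[1]$. If $K$ has type~2, it is the first comparison of this type for $c$, so $\sigma_c[2]=x_c[2]\le x_d[2]\le\sigma_d[2]$. Thus $(\sigma_c)$ is a solution.

For \textsc{DPP}, split one wire into two vertices, one keeping the incoming arc and one keeping the outgoing arc. The new digraph has a Hamiltonian path if and only if $D$ has a Hamiltonian cycle.
\end{proof}

\section{An \XP{} Algorithm for DPP}\label{sec:xp}

This section proves our main result. All constants introduced below are computable from the parameters on which they depend.

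\begin{theorem}\label{thm:main}
For all fixed $\alpha$ and $k$, \textsc{MWL} with $k$ pairs can be solved in polynomial time on digraphs of independence number at most $\alpha$.
\end{theorem}

\begin{corollary}\label{cor:pp}
For every fixed $\alpha$, a minimum path partition of a digraph of independence number at most $\alpha$ can be found in polynomial time. Thus \textsc{DPP} is in \XP{} when parameterized by the independence number alone.
\end{corollary}
\begin{proof}
A minimum path partition has at most $\alpha$ paths. Apply Theorem~\ref{thm:main} with unit weights to every pattern with at most $\alpha$ pairs, and keep a smallest linkage that covers all vertices.
\end{proof}

\subsection{Sparse sets}

A set $A\subseteq V(G)$ is \emph{$T$-sparse} in $G$ if there are no $T$-sets $U\subseteq V(G)\setminus A$ and $W\subseteq A$ with $U\Rightarrow W$. A \emph{$T$-sparse ordering} of $G$ is a linear ordering of $V(G)$ whose prefixes are all $T$-sparse.

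\begin{lemma}\label{lem:sparse}
Fix $\alpha$ and $T$, let $R=R(\alpha,T)$, and let $G$ be an $n$-vertex digraph with $\alpha(G)\le\alpha$.
\begin{enumerate}
\item[(a)] $G$ has at most $(n+1)^R$ sets that are $T$-sparse. In polynomial time one can list them, and find a $T$-sparse ordering if one exists.
\item[(b)] The forward arcs of a $T$-sparse ordering form an acyclic spanning subdigraph of independence number less than $(\alpha+1)R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem:ramsey} with all sets equal, every $R$-set $X$ contains $T$-sets with $U\Rightarrow W$. No sparse set meets $X$ exactly in $W$. So the sparse sets shatter no $R$-set, and by the Sauer--Shelah lemma~\cite{Sauer,Shelah} there are at most $\sum_{i<R}\binom ni\le(n+1)^R$ of them. Sparseness can be tested by brute force, and if $A$ is sparse in $G$, then $A\setminus\{v\}$ is sparse in $G-v$. Hence we can build the list by inserting the vertices of $G$ one at a time. A sparse ordering corresponds to a sequence of listed sets from $\emptyset$ to $V(G)$ that grows by one vertex per step, and is found by graph search.

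(b) Suppose that $(\alpha+1)R$ vertices span no forward arc. Split them into $\alpha+1$ consecutive groups of size $R$. Lemma~\ref{lem:ramsey} gives $T$-sets with $U\Rightarrow W$ in different groups. These arcs point backwards, so some prefix contains $W$ and avoids $U$, a contradiction.
\end{proof}

\subsection{Rings and orderings}

Let $\cQ$ be a path partition of $D$, and let $G$ be a subdigraph of $D$, not necessarily spanning. A \emph{segment} is a subpath of a path of $\cQ$ whose start and end lie in $V(G)$. Its arcs need not belong to~$G$. An \emph{$s$-bundle} is a linkage of $s$ segments. We regard each $s$-subset of $V(G)$ as a bundle of one-vertex segments.

Let $\Gamma_s$ be the digraph on all $s$-bundles that has an arc from $B$ to $B'$ whenever $\Out(B)\Rightarrow\In(B')$ in $G$. In this auxiliary digraph we allow loops. An \emph{$s$-ring of $(G,\cQ)$ of length $r\ge1$} is a closed walk $(B_1,\dots,B_r)$ in $\Gamma_s$, with indices read modulo $r$. Different bundles of a ring may intersect. A \emph{vertex ring} of $G$ is a ring all of whose segments are single vertices; this notion does not depend on $\cQ$.

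We first show that long rings yield short ones.

\begin{lemma}\label{lem:short}
Let $\alpha(G)\le\alpha$. If $(G,\cQ)$ has an $R(\alpha,s)$-ring, then it has an $s$-ring of length at most $3\alpha+3$. If the former is a vertex ring, so is the latter.
\end{lemma}
\begin{proof}
Going around the ring twice gives a closed walk $B_0,B_1,\dots,B_{2r}=B_0$. Choose $s$-bundles $C_i\subseteq B_{2i}$ for $0\le i\le r$, with $C_r=C_0$. Say that $i$ \emph{reaches} $j$ if $\Gamma_s$ has a walk of length 2 or 3 from $C_i$ to $C_j$ whose inner bundles are vertex sets or subsets of the given bundles. Then $i-1$ reaches $i$ for all $i\in[r]$. Moreover:
\begin{equation}\label{eq:reach}
\text{among any $\alpha+1$ indices in $[r]$ there are $i\ne j$ such that $i-1$ reaches $j$.}
\end{equation}
Indeed, Lemma~\ref{lem:ramsey} gives $i\ne j$ and $s$-sets $U\subseteq\In(B_{2i-1})$, $W\subseteq\In(B_{2j-1})$ with $U\Rightarrow W$. If $C$ is the set of segments of $B_{2j-1}$ that start in $W$, then $C_{i-1},U,C,C_j$ is a walk.

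If some index reaches itself, we are done, so assume that none does. Choose $u<v$ with $v-u$ minimum such that $v$ reaches $u$ or $(u,v)=(0,r)$. Put $u_0=u$. As long as $u_h<v$, let $u_{h+1}$ be the largest index at most $v$ that $u_h$ reaches; note that $u_{h+1}>u_h$.

Suppose that $u_\alpha$ is defined and smaller than $v$. By~\eqref{eq:reach} for $u_0+1,\dots,u_\alpha+1$, some $u_g$ reaches some $u_h+1$ with $g\ne h$. If $g<h$, then $u_{g+1}<u_h+1\le v$, contradicting the choice of $u_{g+1}$. If $g>h$, then $u<u_h+1\le u_g<v$, so either $u_g$ reaches itself or $v-u$ was not minimum.

Hence $u_h=v$ for some $h\le\alpha$, and there is a walk of positive length at most $3\alpha$ from $C_u$ to $C_v$. At most three more arcs close it.
\end{proof}

\begin{lemma}\label{lem:order}
For all $\alpha,p,s\ge1$ there is $T=T(\alpha,p,s)$ with the following property. Suppose that $\alpha(G)\le\alpha$, that $|\cQ|\le p$, and that $(G,\cQ)$ has no $s$-ring of length at most $3\alpha+3$. Then $G$ has a $T$-sparse ordering such that, for every prefix $A$, no $T$-bundle has all its starts outside $A$ and all its ends in $A$.
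\end{lemma}
\begin{proof}
Let $t=R(\alpha,s)$ and $b=R(\alpha,t)$. By Lemma~\ref{lem:short}, $\Gamma_t$ is acyclic. The \emph{rank} of a $t$-subset of $V(G)$ is its position in a fixed topological ordering of $\Gamma_t$, so ranks increase along walks. Put $m=\alpha\bigl(2t\binom bt+1\bigr)$.

\begin{claim}\label{cl:transversal}
Let $Y_1,\dots,Y_m\subseteq V(G)$ be disjoint $b$-sets. There are a $t$-subset $Y$ of one of them, and a set $Z$ of $t$ vertices taken from $t$ different sets $Y_i$, such that $Z\Rightarrow Y$. The same holds with $Y\Rightarrow Z$ in place of $Z\Rightarrow Y$.
\end{claim}
\begin{claimproof}
For $i\ne j$, draw an arc from $i$ to $j$ if some vertex of $Y_i$ has $t$ out-neighbors in $Y_j$. By Lemma~\ref{lem:ramsey}, this digraph on $[m]$ has independence number at most $\alpha$. By Tur\'an's theorem, its underlying graph has average degree at least $m/\alpha-1$. So some $j$ has in-degree at least $t\binom bt$, and $t$ of its in-neighbors use the same $t$-subset of $Y_j$. For the second statement, reverse all arcs.
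\end{claimproof}

By Ramsey's theorem there is $\ell\ge b$ such that, for every 2-coloring of the $t$-subsets of an $\ell$-set, some $b$-subset is monochromatic. Along each path of $\cQ$, group the vertices that belong to $G$ into consecutive \emph{blocks} of size $\ell$, leaving fewer than $\ell$ of them over. The \emph{height} of a block $K$ is the minimum, over all $b$-sets $Y\subseteq K$, of the largest rank of a $t$-subset of $Y$. Blocks are disjoint, so their heights are distinct. List them as $K_1,K_2,\dots$ by increasing height.

Fix a block $K_h$. Let $A_h=K_1\cup\dots\cup K_h$, and let $A_h'$ be the union of the other blocks. Call a $t$-set \emph{early} if its rank is at most the height of $K_h$, and \emph{late} otherwise. No walk in $\Gamma_t$ leads from a late set to an early set. Every block in $A_h$ contains a $b$-set whose $t$-subsets are all early. A block in $A'_h$ contains no such $b$-set, so it contains one whose $t$-subsets are all late. Put $T_0=2mp\ell$.

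\begin{claim}\label{cl:earlylate}
For every $T_0$-set $W\subseteq A_h$, some $t$-bundle with all starts in $W$ has an arc in $\Gamma_t$ to an early set. For every $T_0$-set $U\subseteq A'_h$, some $t$-bundle with all ends in $U$ has an arc in $\Gamma_t$ from a late set.
\end{claim}
\begin{claimproof}
The set $W$ meets at least $2mp$ blocks, and hence meets $2m$ blocks $L_1,\dots,L_{2m}$ that lie in this order on one path of $\cQ$. For $i\in[m]$, choose $w_i\in W\cap L_{2i-1}$ and a $b$-set $Y_i\subseteq L_{2i}$ whose $t$-subsets are all early. Claim~\ref{cl:transversal} gives $Z\Rightarrow Y$ with $Y$ early. For each $z\in Z$, say $z\in Y_i$, take the segment from $w_i$ to $z$. These $t$ segments are disjoint and form the required bundle. The second statement is symmetric, with $Y_i\subseteq L_{2i-1}$ and with segments ending in $U\cap L_{2i}$.
\end{claimproof}

Thus, for $T_0$-sets $U\subseteq A'_h$ and $W\subseteq A_h$, each of the following would give a walk from a late set to an early set, and is therefore impossible:
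\begin{enumerate}
\item[(i)] $U\Rightarrow W$;
\item[(ii)] $U\Rightarrow\In(C)$ and $\Out(C)\Rightarrow W$ for some $t$-bundle $C$.
\end{enumerate}

Let $T_1$ be such that every 9-coloring of the pairs in $[T_1]$ has a monochromatic set of size $3T_0$. Suppose that $S_1,\dots,S_{T_1}$ are disjoint segments from $A'_h$ to $A_h$. For $i<j$, record whether $G$ has the arc from the start of $S_i$ to the start of $S_j$, only the opposite arc, or neither. Record the same for the ends. Choose $3T_0$ segments on which both records are constant. As $3T_0>\alpha$, neither record is ``neither''. Split these segments into three groups of size $T_0$ by their indices, and take a $t$-bundle $C$ from the middle group. The set $U$ of starts of one outer group satisfies $U\Rightarrow\In(C)$, and the set $W$ of ends of one outer group satisfies $\Out(C)\Rightarrow W$. This is (ii), so no such segments exist.

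Now order $V(G)$ by listing the leftover vertices, then $K_1$, then $K_2$, and so on. Let $A$ be a prefix. Ignore the leftover vertices and the at most one block that $A$ splits; these are at most $(p+1)\ell$ vertices. Then either $A$ becomes empty, or $A$ and its complement become $A_h$ and $A_h'$ for some $h$. Hence $T=T_1+(p+1)\ell$ has the required properties.
\end{proof}

\subsection{Rerouting along a ring}

In this subsection, $G$ is a spanning subdigraph of $D$ with $\alpha(G)\le\alpha$. Arcs of $D$ outside $G$ are called \emph{foreign}. Cutting a path just after a segment creates a new path whose start we do not control. The next lemma removes such uncontrolled starts and ends while keeping every vertex covered.

\begin{lemma}\label{lem:open}
For all $\mu\ge\alpha$ there is $s_0=s_0(\alpha,\mu)\ge\mu$ with the following property. Let $P$ be a path in $D$, let $\cS$ be a linkage of $s_0$ subpaths of $P$, and let $\alpha\le m\le\mu$. In polynomial time one can partition $V(P)$ into $m+2$ paths that use only arcs of $P$ and of $G$:
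\begin{itemize}
\item a \emph{first} path, from the start of $P$ to $\Out(\cS)$;
\item $m$ \emph{middle} paths, from $\In(\cS)$ to $\Out(\cS)$;
\item a \emph{last} path, from $\In(\cS)$ to the end of $P$.
\end{itemize}
If every member of $\cS$ contains a foreign arc, then some such partition omits a foreign arc of $P$.
\end{lemma}
\begin{proof}
Let $a=\alpha+1$, and let $q\ge\mu+2\alpha+2$ be a multiple of $a!$. Put $J=qa^a$ and $s_0=2a(J+1)$. Discard every second member of $\cS$ along $P$, so that any two remaining members are separated by at least one vertex. Delete $a-1$ arcs of $P$ to split it into consecutive subpaths $Q_1,\dots,Q_a$, each containing $J+1$ members of $\cS$. For $j\in[J]$, the \emph{$j$-th gap} of $Q_i$ is the non-empty subpath strictly between its $j$-th and $(j+1)$-st member.

For each $j$, apply Lemma~\ref{lem:merge} to the $j$-th gaps of $Q_1,\dots,Q_a$. This gives $a-1$ paths that cover these gaps. Each of them runs from the start of the gap of some $Q_i$ to the end of the gap of some $Q_{\pi_j(i)}$. Here $\pi_j$ is an injective partial map from $[a]$ to $[a]$, undefined at exactly one point. There are at most $a^a$ such maps, so there are $j_1<\dots<j_q$ with the same map $\pi$. We carry out the replacement only for these $q$ indices.

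Removing the gaps $j_1,\dots,j_q$ splits $Q_i$ into \emph{pieces} $Q_{i,0},\dots,Q_{i,q}$. The piece $Q_{i,l}$ begins with a whole member of $\cS$ if $l>0$, and finishes with one if $l<q$. For each $l\in[q]$ and each $i$ in the domain of $\pi$, one of the paths obtained for $j_l$, together with two arcs of $P$, joins $Q_{i,l-1}$ to $Q_{\pi(i),l}$. Every join increases the second index, so no cycle arises. We obtain a partition of $V(P)$ into $a(q+1)-(a-1)q=q+a$ paths, which we call \emph{strands}.

Call $i\in[a]$ \emph{periodic} if it lies on a cycle of $\pi$. At least one index is not periodic. Consider the strand that begins with $Q_{i,0}$. If $i$ is periodic, then $\pi^q(i)=i$, as $a!$ divides $q$, and the strand ends at the end of $Q_i$. Otherwise $\pi^q(i)$ is undefined, as $\pi$ is injective and $q\ge a$, and the strand finishes with a piece $Q_{i',l}$ with $l<q$.

Now restore the $a-1$ arcs between $Q_1,\dots,Q_a$. By the previous paragraph, the only restored arc that can follow the one into $Q_i$ is the one into $Q_{i+1}$. So again no cycle arises, and we have $q+1$ paths. The path beginning at the start of $P$ stops with the strand of the smallest non-periodic index, and hence differs from the path containing the end of $P$. These two are our first and last path. Every path except the first begins with a piece $Q_{i,l}$ with $l>0$, and every path except the last finishes with a piece $Q_{i,l}$ with $l<q$. So the other $q-1$ paths are middle paths, and each of them contains a member of $\cS$. Repeated use of Lemma~\ref{lem:merge} reduces their number to $m$.

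Suppose that every member of $\cS$ contains a foreign arc. Before the final reduction, take $2\alpha+1$ middle paths and delete a foreign arc $u_iv_i$ from the $i$-th of them. Let $\cP_1$ be the linkage of initial parts and $\cP_2$ the linkage of final parts. Call $i$ \emph{left-removable} if $V(\cP_1)$ can be partitioned into $2\alpha$ paths, using arcs of $\cP_1$ and $G$, that start in $\In(\cP_1)$ and end at the vertices $u_j$ with $j\ne i$. Lemma~\ref{lem:merge}, applied to any $\alpha+1$ paths of $\cP_1$, shows that one of their indices is left-removable. So at most $\alpha$ indices are not left-removable. Define \emph{right-removable} indices symmetrically, using $\cP_2$ and the starts $v_j$. Again at most $\alpha$ indices fail, so some $i$ is removable on both sides. The arcs $u_jv_j$ with $j\ne i$ join the two new partitions into $2\alpha$ middle paths that avoid $u_iv_i$. We now have $q-2\ge m$ middle paths and finish as before.
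\end{proof}

\begin{lemma}\label{lem:reroute}
For all $\alpha,p\ge1$ there is $s=s(\alpha,p)$ with the following property. Let $\cQ$ be a path partition of $D$ with at most $p$ paths, let $\cP\subseteq\cQ$, and let $(B_1,\dots,B_r)$ be an $s$-ring of $(G,\cQ)$ with $r\le3\alpha+3$.
\begin{enumerate}
\item[(a)] Given $i,j\in[r]$, one can find in polynomial time a linkage $\cP'$ in $D$ with the same pattern as $\cP$, and a path $S$ from $\In(B_i)$ to $\Out(B_j)$ disjoint from $\cP'$, such that $V(\cP)\subseteq V(\cP')\cup V(S)$.
\item[(b)] Suppose that $G$ is acyclic and that $\cQ\setminus\cP$ uses no foreign arc. Then $D$ has a linkage $\cP'$ with the same pattern as $\cP$, with $V(\cP)\subseteq V(\cP')$, and with fewer foreign arcs than $\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu=4\alpha+4$, $s_0=s_0(\alpha,\mu)$ and $s=(3\alpha+3)ps_0$. We first choose disjoint subpaths $H_1,\dots,H_r$ of paths of $\cQ$ such that $H_h$ contains a set $\cS_h$ of $s_0$ segments of $B_h$. The argument is as in~\cite{CSS19}. From each bundle keep $rs_0$ segments that lie on a single path of $\cQ$. On such a path, take the shortest initial subpath that contains $s_0$ kept segments of some $B_h$ for which $H_h$ is not yet defined, and let it be $H_h$. Remove it, together with all segments that meet it, and repeat. By minimality, each round costs every remaining bundle at most $s_0$ segments. So all $H_h$ get defined.

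Call $h$ \emph{active} if $H_h$ lies on a path of $\cP$. An \emph{itinerary} is a possibly empty sequence of consecutive indices modulo $r$. Give each active $h$ the itinerary $h+1,\dots,h+r-1$. If there is an active index, extend one of these itineraries by $\alpha r$ further terms. In case (a), add one more itinerary $i,i+1,\dots,j$, with between $1$ and $r$ terms. Let $m_h$ be the total number of occurrences of $h$ in all itineraries. Then $m_h\le r+\alpha+1\le\mu$, and $m_h\ge\alpha$ if $h$ is active.

For active $h$, apply Lemma~\ref{lem:open} to $H_h$, $\cS_h$ and $m_h$. For any other $h$, take $m_h$ members of $\cS_h$ as its middle paths; they avoid $V(\cP)$. Replace the occurrences of $h$ in the itineraries by its $m_h$ middle paths, using each once. Since $\Out(B_h)\Rightarrow\In(B_{h+1})$, arcs of $G$ join the paths of each itinerary into one path. The additional itinerary in case (a) yields $S$. For active $h$, put the first path of $H_h$ in front of its itinerary and the last path of $H_h$ behind it. This gives a path with the same start and end as $H_h$, and we substitute it for $H_h$ in $\cP$. The resulting linkage $\cP'$ has the same pattern as $\cP$, and every first, middle and last path has been used exactly once. This proves (a).

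For (b), suppose that every $\cS_h$ has a member without foreign arcs. These $r$ disjoint members would form a cycle of $G$, which is impossible. So for some $h$, all members of $\cS_h$ contain a foreign arc, and this $h$ is active. Use the last statement of Lemma~\ref{lem:open} for $H_h$. The construction then removes a foreign arc from $\cP$ and adds none.
\end{proof}

\subsection{Adding arcs}

Fix $\alpha$ and $k$, and put
\[
p=k+\alpha+1,\qquad s=s(\alpha,p),\qquad T=T(\alpha,p,s).
\]
Let $\alpha(D)\le\alpha$. The following rules apply to distinct vertices $x,y$ such that $xy$ is not an arc of~$D$.

\smallskip\noindent\textbf{Rule 1.} If $D$ has a vertex $s$-ring $(Z_1,\dots,Z_r)$ with $r\le3\alpha+3$ and $x,y\in Z_1\cup\dots\cup Z_r$, add the arc $xy$.

\smallskip\noindent\textbf{Rule 2.} If $D[N^+(x)\cap N^-(y)]$ has no $T$-sparse ordering, add the arc $xy$.

\smallskip
Rule~1 can be tested in polynomial time by exhaustive search, and Rule~2 by Lemma~\ref{lem:sparse}(a). Neither rule increases the independence number.

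\begin{lemma}\label{lem:safe}
Suppose that one of the rules applies to $x,y$. Given a linkage $\cL$ of $k$ paths in $D+xy$, one can find in polynomial time a linkage $\cL'$ in $D$ with the same pattern and with $V(\cL)\subseteq V(\cL')$.
\end{lemma}
\begin{proof}
We may assume that $\cL$ uses $xy$. Deleting this arc leaves a linkage $\cP$ of $k+1$ paths in $D$. Add at most $\alpha$ paths to obtain a path partition $\cQ$ of $D$, so that $|\cQ|\le p$. We claim that $(D,\cQ)$ has an $s$-ring $(B_1,\dots,B_r)$ with $r\le3\alpha+3$ such that $\{x\}\Rightarrow\In(B_i)$ and $\Out(B_j)\Rightarrow\{y\}$ for some $i,j$.

For Rule~1, take the given ring, and choose $i,j$ with $x\in Z_{i-1}$ and $y\in Z_{j+1}$. For Rule~2, apply Lemma~\ref{lem:order} with $G=D[N^+(x)\cap N^-(y)]$. As $G$ has no $T$-sparse ordering, $(G,\cQ)$ has an $s$-ring of length at most $3\alpha+3$. It is also a ring of $(D,\cQ)$, and any $i,j$ will do. In both cases the ring consists of a bounded number of segments, so exhaustive search finds it.

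Apply Lemma~\ref{lem:reroute}(a) with $G=D$. In $\cP'$, the vertex $x$ is still an end and $y$ is still a start. Joining $x$ to $y$ through $S$ gives $\cL'$.
\end{proof}

\begin{lemma}\label{lem:acyclic}
There is $\gamma=\gamma(\alpha,k)$ such that, if $\alpha(D)\le\alpha$ and neither rule applies to any pair, one can find in polynomial time an acyclic spanning subdigraph $F$ of $D$ with $\alpha(F)\le\gamma$.
\end{lemma}
\begin{proof}
Call $X\subseteq V(D)$ \emph{$c$-light} if $D[X]$ has an acyclic spanning subdigraph of independence number at most $c$, called a \emph{witness}. (For a tournament, the least such $c$ is its clique number in the sense of~\cite{AACL}, which is unbounded in general.) We use three facts; in each, a new witness is easily computed from the given ones.
\begin{enumerate}
\item[(L1)] Subsets of $c$-light sets are $c$-light.
\item[(L2)] The union of a $c$-light set and a $c'$-light set is $(c+c')$-light. Indeed, make the sets disjoint by (L1) and take the union of the witnesses.
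\item[(L3)] If $X_1,\dots,X_m$ are $c$-light and $X_i\Rightarrow X_j$ for all $i<j$, then their union is $c$-light. Indeed, add all arcs from $X_i$ to $X_j$, $i<j$, to the witnesses.
\end{enumerate}
Let $\overline D$ be the complement of $D$: its arcs are the pairs $xy$ with $x\ne y$ that are not arcs of $D$. Put $c=(\alpha+1)R(\alpha,T)$ and $t=R(\alpha,s)$. Since Rule~2 does not apply, Lemma~\ref{lem:sparse} gives:
\begin{equation}\label{eq:local}
\text{for every arc $xy$ of $\overline D$, the set $N^+(x)\cap N^-(y)$ is $c$-light.}
\end{equation}
Here and below, neighborhoods and adjacency refer to $D$.

\begin{claim}\label{cl:dom}
Every $X\subseteq V(D)$ has subsets $S,S'$ of size less than $2t$ with the following properties. Each vertex of $X\setminus S$ that is adjacent to all of $S$ has an in-neighbor in $S$. Each vertex of $X\setminus S'$ that is adjacent to all of $S'$ has an out-neighbor in $S'$.
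\end{claim}
\begin{claimproof}
We may assume $|X|\ge t$. Fix any ordering of $V(D)$, and obtain $G$ by deleting the backward arc of every 2-cycle of $D$. Then $\alpha(G)\le\alpha$. Suppose that $G$ has a vertex $t$-ring. By Lemma~\ref{lem:short}, it has a vertex $s$-ring of length at most $3\alpha+3$. As Rule~1 does not apply, any two vertices of this ring form a 2-cycle in $D$. So all arcs of $G$ among them point forwards, although they contain a closed walk. This is a contradiction.

Hence the relation $\Rightarrow$ of $G$ is acyclic on the $t$-subsets of $X$. Choose a $t$-set $Z\subseteq X$ such that no $t$-set $Y\subseteq X$ satisfies $Y\Rightarrow Z$ in $G$. Let $S$ consist of $Z$ and the fewer than $t$ vertices $v\in X$ with $\{v\}\Rightarrow Z$ in $G$. For $v\in X\setminus S$ there is $z\in Z$ such that $vz$ is not an arc of $G$. If $v$ and $z$ are adjacent, then $zv$ is an arc. The set $S'$ is obtained symmetrically.
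\end{claimproof}

We show by induction on $a$ that every $X$ with $\alpha(D[X])\le a$ is $c_a$-light, where $c_0=0$ and $c_a=72t^2(c+c_{a-1}+1)$. The case $a=0$ is trivial. Let $a\ge1$ and put $e=c+c_{a-1}+1$.

List the strong components $X_1,X_2,\dots$ of $\overline D[X]$ so that no arc of $\overline D$ goes from an earlier one to a later one. Then $X_i\Rightarrow X_j$ in $D$ for $i<j$. By (L3), we may assume that $\overline D[X]$ is strongly connected and that $|X|\ge2$.

For $z\in X$, let $I(z)$ consist of $z$ and all vertices of $X$ not adjacent to $z$. Then $\alpha(D[I(z)\setminus\{z\}])\le a-1$, so $I(z)$ is $(c_{a-1}+1)$-light. For $x,y\in X$, let $M(x,y)=X\cap N^+(x)\cap N^-(y)$. A vertex of $X\setminus I(z)$ has an arc to or from $z$, and therefore
\begin{equation}\label{eq:triangle}
M(x,y)\subseteq M(x,z)\cup M(z,y)\cup I(z)\qquad\text{for all }x,y,z\in X.
\end{equation}
By~\eqref{eq:local} and~\eqref{eq:triangle}, $M(x,y)$ is $je$-light whenever $\overline D[X]$ has a path of length $j\ge1$ from $x$ to $y$. The next claim removes the dependence on $j$.

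\begin{claim}\label{cl:M}
$M(x,y)$ is $17e$-light for all $x,y\in X$.
\end{claim}
\begin{claimproof}
First let $x\ne y$. Take a shortest path $x=z_0,z_1,\dots,z_m=y$ in $\overline D[X]$, and let $L_i$ be the set of vertices at distance $i$ from $x$ in $\overline D[X]$. These sets partition $X$, and $z_i\in L_i$. For $j\ge i+2$, no arc of $\overline D$ goes from $L_i$ to $L_j$, so $L_i\Rightarrow L_j$ in $D$.

Given $i$, put $g=\min\{\max\{i-2,0\},m-1\}$ and $h=\min\{i+2,m\}$. Then $1\le h-g\le4$. Let $v\in L_i\cap M(x,y)$. We have $g=0$ or $g\le i-2$, so $z_gv$ is an arc of $D$. We have $h=m$ or $h=i+2$, so $vz_h$ is an arc of $D$. Thus $L_i\cap M(x,y)\subseteq M(z_g,z_h)$, and this set is $4e$-light. Apply (L3) to the even layers and to the odd layers separately, and then apply (L2). This shows that $M(x,y)$ is $8e$-light.

For $x=y$, use~\eqref{eq:triangle} with any $z\ne x$.
\end{claimproof}

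By Claim~\ref{cl:dom}, $X$ is covered by the sets $M(x,y)$ with $x\in S$, $y\in S'$, and the sets $I(z)$ with $z\in S\cup S'$. Since $4t^2\cdot17e+4te\le c_a$, the set $X$ is $c_a$-light. This completes the induction, and we put $\gamma=c_\alpha$.

All steps are constructive. A call for the value $a$ does polynomial work and makes at most one call for the value $a-1$ per vertex $z$. The recursion has depth at most $\alpha$, so the total time is polynomial.
\end{proof}

\subsection{The dynamic program}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(D,w,\Pi)$ be an instance with $n$ vertices. Apply Rules 1 and 2, one arc at a time, until neither applies. This takes fewer than $n^2$ steps and yields a digraph $D^*\supseteq D$. By Lemma~\ref{lem:safe}, applied to the added arcs in reverse order, any linkage of $D^*$ with pattern $\Pi$ can be turned in polynomial time into one of $D$ without losing a vertex. The weights are non-negative, so it suffices to solve the instance $(D^*,w,\Pi)$.

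Compute $F$ by Lemma~\ref{lem:acyclic}, and put $s^*=s(\gamma,k+\gamma)$ and $T^*=T(\gamma,k+\gamma,s^*)$.

\begin{claim}\label{cl:structure}
If the instance is feasible, there are an optimal linkage $\cL$ in $D^*$ and a $T^*$-sparse ordering of $F$ such that the restriction of $\cL$ to any prefix has at most $k+T^*$ paths.
\end{claim}
\begin{claimproof}
Among the optimal linkages, choose $\cL$ with the fewest arcs outside $F$. Partition the uncovered vertices into at most $\gamma$ paths of $F$, and add these to $\cL$ to obtain a path partition $\cQ$ of $D^*$. If $(F,\cQ)$ had an $s^*$-ring of length at most $3\gamma+3$, then Lemma~\ref{lem:reroute}(b), with $G=F$ and $\cP=\cL$, would contradict the choice of $\cL$. So Lemma~\ref{lem:order} gives a $T^*$-sparse ordering of $F$.

Let $A$ be a prefix. The arcs of $\cL$ that enter $A$ are pairwise disjoint, so they form a bundle. By Lemma~\ref{lem:order}, there are fewer than $T^*$ of them. Every path of the restriction of $\cL$ to $A$ starts at the head of such an arc or in $\In(\cL)$.
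\end{claimproof}

A \emph{state} is a pair $(A,\Sigma)$, where $A$ is $T^*$-sparse in $F$ and $\Sigma\subseteq A\times A$ has at most $k+T^*$ elements. By Lemma~\ref{lem:sparse}(a), the states can be listed in polynomial time. For states $(A,\Sigma)$ and $(A\cup\{v\},\Sigma')$ with $v\notin A$, there is a transition of gain $0$ if $\Sigma'=\Sigma$. There is a transition of gain $w(v)$ if $\Sigma'$ arises from $\Sigma$ by one of these operations:
\begin{itemize}
\item add the pair $(v,v)$;
\item replace a pair $(x,y)$ by $(x,v)$, where $yv$ is an arc of $D^*$;
\item replace a pair $(x,y)$ by $(v,y)$, where $vx$ is an arc of $D^*$;
\item replace two different pairs $(x,y)$, $(x',y')$ by $(x,y')$, where $yv$ and $vx'$ are arcs of $D^*$.
\end{itemize}
By induction, every sequence of transitions from $(\emptyset,\emptyset)$ to $(A,\Sigma)$ builds a linkage in $D^*[A]$ with pattern $\Sigma$, whose weight is the total gain. Conversely, if the instance is feasible, the restrictions in Claim~\ref{cl:structure} give a sequence that ends in $(V(D),\Pi)$ and has optimal gain. So it remains to find a path of maximum gain between two given states in an acyclic digraph of polynomial size.
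\end{proof}

\section{Cycle and Maximization Variants}\label{sec:var}

Theorem~\ref{thm:main} applies to any structure that becomes a linkage after deleting a bounded number of arcs.

\begin{corollary}\label{cor:var}
For fixed $\alpha$ and $k$, each of the following can be found, or shown not to exist, in polynomial time in digraphs of independence number at most $\alpha$:
\begin{enumerate}
\item[(a)] a longest path and a longest cycle, and in particular a Hamiltonian cycle;
\item[(b)] at most $k$ disjoint paths, or at most $k$ disjoint cycles, that cover a vertex set of maximum weight, for non-negative weights;
\item[(c)] a Hamiltonian cycle through $k$ prescribed arcs.
\end{enumerate}
\end{corollary}
\begin{proof}
For (b), try all patterns with at most $k$ pairs. In the case of cycles, allow only pairs $(x,y)$ such that $yx$ is an arc. Part (a) is the case of $k=1$ and unit weights. For (c), try all cyclic orders $u_1v_1,\dots,u_kv_k$ of the prescribed arcs, and look for a path partition with the pairs $(v_i,u_{i+1})$, $i\in[k]$, where $u_{k+1}=u_1$.
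\end{proof}

Gerke, Guo, Gutin, Hao, Veeranonchai and Yeo~\cite{GGGHVY} consider Hamiltonian paths and cycles of the underlying graph, and count the arcs that they traverse backwards. They prove that a digraph with $\alpha=2$ has such a path (cycle) with a constant number of backward arcs whenever its underlying graph is connected (2-connected), and they ask for the complexity of minimizing this number. Deleting the backward arcs leaves a path partition of bounded size. Hence we can try all choices of these arcs and of their order, and Theorem~\ref{thm:main} solves both minimization problems in polynomial time.

\section{Conclusions}\label{sec:concl}

On digraphs, \textsc{Path Partition} and \textsc{Hamiltonian Cycle} are in \XP{} and \Wone-hard when parameterized by the independence number. The restrictions in Theorem~\ref{thm:main} are necessary unless $\textsf{P}=\NP$. If $k$ is unbounded, the problem is \NP-hard on tournaments~\cite{GLS}. If $\alpha$ is unbounded, it contains \textsc{Hamiltonian Path}. With weights on arcs instead of vertices, it contains the traveling salesperson problem on complete digraphs.

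Our exponent comes from repeated use of Ramsey's theorem and is very large. Can \textsc{DPP} be solved in time $n^{\mathrm{poly}(\alpha)}$? Is there a practical algorithm for $\alpha=2$?

For undirected graphs, Fomin et al.~\cite{FGJKSS} obtain more. In \FPT{} time for the parameter $d$, they find a path partition $\cP$ that is either minimum or comes with an independent set of size $|\cP|+d$. We do not know whether this is possible in polynomial time for digraphs, even for $d=1$.

Finally, our rerouting relies on the paths being disjoint. It would be interesting to know whether the covering variants considered in~\cite{FFMPR}, in which paths may share vertices, are also polynomial on digraphs of bounded independence number.

\end{document}
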